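\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Endpoint jump inequalities below $L\log L$]{Endpoint jump inequalities for rough singular integrals below $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhojak and Shrivastava proved weak type $(1,1)$ jump and variation inequalities for rough singular integrals with $\Omega\in L\log L(\Sp^{d-1})$. We show that the supremum over the jump size may be taken pointwise, and that in the plane the odd part of $\Omega$ need only belong to $L(\log L)^\gamma$ for some $\gamma>1/2$. In the other direction, for every $d\ge2$ we find an odd $\Omega\in H^1(\Sp^{d-1})$ for which neither the singular integral nor the rough maximal operator is of weak type $(1,1)$. This answers two questions of Stein in the negative.
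\end{abstract}

\maketitle

\section{Introduction}

One way to prove that a family of functions $\{F_t\}$ converges almost everywhere is to count its oscillations. Unlike a maximal inequality, such a count gives convergence without the help of a dense class. For $1\le q<\infty$ the $q$-variation is
\[
V_q(F_t)=\sup_{t_0<\dots<t_N}\Big(\sum_{i=1}^N|F_{t_i}-F_{t_{i-1}}|^q\Big)^{1/q}.
\]
The jump function $N_\lambda(F_t)$ is the supremum of those $N$ for which there are $s_1<t_1\le s_2<\dots\le s_N<t_N$ with $|F_{t_i}-F_{s_i}|>\lambda$ for all $i$.

Inequalities for these quantities go back to L\'epingle \cite{Le} for martingales and to Bourgain \cite{Bo} for ergodic averages. Campbell, Jones, Reinhold and Wierdl \cite{CJRW1,CJRW2} brought them to singular integrals, and Jones, Seeger and Wright \cite{JSW} gave a general framework. We study how rough the kernel may be if they are to hold at $p=1$.

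\subsection{Rough singular integral operators}
Let $d\ge2$, let $\Omega\in L^1(\Sp^{d-1})$ have mean zero, and put $K(y)=\Omega(y/|y|)|y|^{-d}$. Define
\begin{gather*}
T_{\Omega,\epsilon}f(x)=\int_{|y|>\epsilon}K(y)f(x-y)\,dy,\quad T_\Omega f=\lim_{\epsilon\to0}T_{\Omega,\epsilon}f,\quad T^*_\Omega f=\sup_{\epsilon>0}|T_{\Omega,\epsilon}f|,\\
M_\Omega f(x)=\sup_{r>0}r^{-d}\int_{|y|<r}|\Omega(y/|y|)f(x-y)|\,dy.
\end{gather*}
Calder\'on and Zygmund \cite{CZ} proved that $T_\Omega$ is bounded on $L^p$, $1<p<\infty$, if the even part of $\Omega$ is in $L\log L$; the odd part need only be integrable. Connett, and Ricci and Weiss, showed that $\Omega\in H^1(\Sp^{d-1})$ also suffices; see \cite{GS}.

For $\Omega\in L\log L$, Christ and Rubio de Francia \cite{CR} proved weak type $(1,1)$ for $M_\Omega$ and, in the plane, for $T_\Omega$; see also Hofmann \cite{Ho}. Seeger \cite{Se} treated $T_\Omega$ in all dimensions, and Lai \cite{Lai} treated $T_\Omega^*$. For general kernels $L\log L$ is the optimal size condition \cite{WZ,Bh}, but this does not decide the matter for odd kernels or for $H^1$. Stein asked whether $T_\Omega$ is of weak type $(1,1)$ for $\Omega\in H^1$, and whether $M_\Omega$ is for $\Omega\in L^1$. See \cite{St,GS}, and \cite{CLW,CJ}, where these questions are recorded as open. Kernels with special geometric structure were treated by Hudson \cite{Hu}, Stefanov \cite{Ste}, and Chen and Ji \cite{CJ}.

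Jump and variation inequalities for $\{T_{\Omega,\epsilon}\}$ with $p>1$ were obtained in \cite{CJRW2,JSW,DHL}. Answering a question from \cite{JSW}, Bhojak and Shrivastava \cite{BS} proved that for $\Omega\in L\log L$,
\begin{equation}\label{BS}
\sup_{\lambda>0}\big|\{x:\lambda N_\lambda(T_{\Omega,\epsilon}f(x))^{1/2}>\alpha\}\big|\lesssim\frac{\|f\|_1}{\alpha},
\end{equation}
and deduced the same bound for $V_q$, $q>2$. Since then, Chen, Liu and Wang \cite{CLW} have proved weighted versions for dyadic and smooth truncations, and Wu \cite{Wu} has proved sparse bounds for $T^*_\Omega$. Both papers make stronger assumptions on $\Omega$.

\section{Notation}
We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $d$, on the exponents $q,\gamma$, and, in Theorem \ref{main} and Section \ref{sec:i}, on $\Omega$. Surface measure is $\sigma$, the side length of a cube $Q$ is $\ell(Q)$, and $p'=p/(p-1)$. We fix an even Schwartz function $\phi$ on $\R^d$ with $\widehat\phi=1$ on $\{|\xi|\le1\}$ and $\widehat\phi=0$ on $\{|\xi|\ge2\}$, and put $\phi_k=2^{-kd}\phi(2^{-k}\cdot)$. The analogous functions on $\R$ are $\varphi$ and $\varphi_k$.

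\section{Main results of the paper}

\begin{theorem}\label{main}
Let $\Omega\in L^1(\Sp^{d-1})$ have mean zero. Assume that either
\begin{enumerate}
\item[(i)] $d\ge2$ and $\Omega\in L\log L$, or
\item[(ii)] $d=2$, the even part of $\Omega$ is in $L\log L$, and the odd part is in $L(\log L)^\gamma$ for some $\gamma>\frac12$.
\end{enumerate}
Then for all $f\in L^1(\R^d)$ and $\alpha>0$,
\begin{equation}\label{mainineq}
\Big|\Big\{x:\sup_{\lambda>0}\lambda N_\lambda(T_{\Omega,\epsilon}f(x))^{1/2}>\alpha\Big\}\Big|\lesssim\frac{\|f\|_1}{\alpha}.
\end{equation}
Consequently $V_q(T_{\Omega,\epsilon}f)$ for $q>2$, $T_\Omega^*f$ and $T_\Omega f$ satisfy the same bound.
\end{theorem}

In \eqref{mainineq}, unlike \eqref{BS}, the jump size may depend on $x$. (For $p>1$ and $\Omega\in L^r$, $r>1$, an inequality in this form is stated in \cite{CDHL}; we do not use it.) To our knowledge, (ii) is new even for $T_\Omega$.

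The natural hope is that the $L^p$ hypotheses, namely $\Omega$ odd and integrable or $\Omega\in H^1$, suffice at $p=1$. They do not, even together.

\begin{theorem}\label{counter}
Let $d\ge2$ and $0<a<\frac12$. There is an odd function
\[
\Omega\in H^1(\Sp^{d-1})\cap L(\log\log L)^a(\Sp^{d-1})
\]
such that neither $T_\Omega$ nor $M_\Omega$ is of weak type $(1,1)$.
\end{theorem}

For this $\Omega$ the variation inequalities and \eqref{BS} fail too, since $T_\Omega^*f>\lambda$ implies $N_\lambda\ge1$. We do not determine the exact size condition for odd kernels. It lies between $L(\log\log L)^{1/2}$ and $L(\log L)^{1/2}$ in the plane, and between $L(\log\log L)^{1/2}$ and $L\log L$ for $d\ge3$.

\section{Methodology of the proofs}

Part (i) follows the scheme of \cite{BS}; the additional input is Lemma \ref{smooth} below.

For (ii), suppose that $\|\Omega\|_1\le1$ and $\|\Omega\|_\infty\le2^n$. The classical argument estimates about $n$ scales by their $L^1$ norms. We use instead a stopping time that depends on the point and on the direction. It tests rectangles of only $\sqrt n$ main eccentricities, and we wait $\sqrt n$ further scales so that the intermediate eccentricities are controlled too. Both steps cost $\sqrt n$, up to logarithms. Paying in $L^1$ for a short range of scales is an idea found in \cite{STW}, and the $L^2$ computations descend from \cite{Co,CR}.

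The counterexample is an average of $2^n$ nested atoms. At each of $n$ levels, one portion of the mass of $f$ is used twice: at large scales as a flat background for another portion, and at small scales on its own. This reuse of mass is adapted from Ornstein's counterexample for iterates of a self-adjoint operator \cite{Or}, as presented by Tao \cite{Tao}.

We now collect the tools. Put
\[
W(F_t)=\sup_{s_1<t_1\le\dots\le s_N<t_N}N^{-1/2}\sum_{i=1}^N|F_{t_i}-F_{s_i}|.
\]
This is a seminorm, lower semicontinuous under pointwise convergence. The $i$-th largest increment is at most $i^{-1/2}\sup_\lambda\lambda N_\lambda^{1/2}$. Hence
\[
\sup_\lambda\lambda N_\lambda^{1/2}\le W\le2\sup_\lambda\lambda N_\lambda^{1/2},\qquad V_q\lesssim W\le V_2\le V_1\quad(q>2),
\]
and it suffices to estimate $W$. The map $f\mapsto(|K|\one_{|y|>\epsilon})*|f|$ is continuous from $L^1$ to $L^1_{\rm loc}$. So we may assume that $f\ge0$ is bounded with compact support, and that $\alpha=1$.

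If the intervals $[t_k,t_{k+1}]$ partition $(0,\infty)$, then cutting each increment at the points $t_k$ gives
\begin{equation}\label{ls}
W(F_t)\lesssim W(F_{t_k}:k\in\Z)+\Big(\sum_kV_2(F_t:t\in[t_k,t_{k+1}])^2\Big)^{1/2},
\end{equation}
and likewise with $V_2$ in place of $W$. In particular, let $U_t=\int_t^\infty u(r)\,dr$, and cut every $[2^j,2^{j+1}]$ into the same number of equal intervals $A_{j,a}$. Then
\begin{equation}\label{cut}
V_2(U_t)\lesssim\sum_aV_2\Big(\sum_{j\ge k}\int_{A_{j,a}}u:k\in\Z\Big)+\Big(\sum_{j,a}\Big(\int_{A_{j,a}}|u|\Big)^2\Big)^{1/2}.
\end{equation}
For $F$ continuous on an interval we have the Rademacher--Menshov inequality \cite{LL}, \cite[Lemma 2.5]{MSZ}:
\begin{equation}\label{RM}
V_2(F_t)\le\sqrt2\sum_{l\ge0}\Big(\sum_{[t,t']}|F_{t'}-F_t|^2\Big)^{1/2},
\end{equation}
where $[t,t']$ runs over the $2^l$ equal parts of the interval. Its discrete form, averaged over signs, gives
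\begin{equation}\label{RM2}
\Big\|V_2\Big(\sum_{r<r_0}v_r:0\le r_0\le A\Big)\Big\|_2\lesssim\log A\,\sup_{\varepsilon_r\in\{0,\pm1\}}\Big\|\sum_r\varepsilon_rv_r\Big\|_2\qquad(A\ge2).
\end{equation}

Call $U\ge0$ \emph{$\eta$-small} if, outside a set of measure $O(\eta\|f\|_1)$, we have $U\le G_1+G_2$ with $\|G_1\|_1\lesssim\eta\|f\|_1$ and $\|G_2\|_2\lesssim\eta\|f\|_1^{1/2}$. Smallness is additive in $\eta$. An $O(1)$-small function exceeds $1$ on a set of measure $O(\|f\|_1)$.

The next lemma is a form of the ordering argument of \cite{KL,Lai,BS}.

\begin{lemma}\label{rank}
Let $\mathcal P$ be a family of dyadic cubes, and let $u_P,v_P$ be functions with $\sum_P\|u_P\|_1<\infty$. Suppose that $\|\sum\varepsilon_Pv_P\|_2\le B$ for all finite sums with $\varepsilon_P=\pm1$. For each integer $A\ge2$, outside a set of measure $O(A^{-1}\sum_P|P|)$,
\[
V_2\Big(\sum_{\ell(P)\ge2^k}u_P:k\in\Z\Big)\le G+2\sum_P\big(|u_P-v_P|+|u_P|\one_{(9P)^c}\big),
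\]
where $\|G\|_2\lesssim B\log A$.
\end{lemma}

\begin{proof}
Let $r(P)$ be the supremum of the lengths $r$ of chains $P=P_0,\dots,P_r$ in $\mathcal P$ with $\ell(P_i)<\ell(P_{i+1})$ and $9P_i\cap9P_{i+1}\ne\emptyset$. Along such a chain $9P\subset27P_i$ for every $i$. So $r(P)\ge A$ implies $9P\subset Z=\{\sum\one_{27P}\ge A\}$, and $Z$ has the stated measure.

Let $x\notin Z$. Among the cubes with $x\in9P$, all ranks $r(P)$ are less than $A$, and a strictly larger cube has a strictly smaller rank. Thus the sums $\sum_{\ell(P)\ge2^k}u_P\one_{9P}(x)$ occur, in monotone order, among the sums $\sum_{r(P)<r_0}u_P\one_{9P}(x)$. Replace $u_P\one_{9P}$ by $v_P$ and apply \eqref{RM2}.
\end{proof}

The following lemma is proved in the Appendix.

\begin{lemma}\label{smooth}
The operator $F\mapsto W(\phi_k*F:k\in\Z)$ is of weak types $(1,1)$ and $(2,2)$. Hence its norm on $L^p$ is $O(p')$ for $1<p\le\frac32$.
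\end{lemma}

\section{Proof of Theorem \ref{main} (i)}\label{sec:i}

Take the Calder\'on--Zygmund decomposition $f=g+\sum_Qb_Q$ at height $1$. Thus $\|g\|_2^2\lesssim\|f\|_1$, $\int b_Q=0$, $\|b_Q\|_1\lesssim|Q|$ and $\sum|Q|\le\|f\|_1$. Write $B_j=\sum_{\ell(Q)=2^j}b_Q$, $K_A=K\one_{|y|\in A}$ and $K_j=K_{[2^j,2^{j+1})}$.

\subsection{Estimate for the good part}
We show that $\|W(T_{\Omega,\epsilon}g)\|_{2,\infty}\lesssim\|g\|_2$, using \eqref{ls} with $t_k=2^k$. If $A$ is one of the $2^l$ equal parts of $[2^j,2^{j+1}]$, then
\begin{equation}\label{FT}
|\widehat{K_A}(\xi)|\lesssim\min\Big\{2^{j-l}|\xi|,\ \int|\Omega(\theta)|\min\big(2^{-l},|2^j\xi\cdot\theta|^{-1}\big)\,d\sigma(\theta)\Big\}.
\end{equation}
Since $\Omega\in L\log L$, we have $\int|\Omega|\log(|\xi|/|\xi\cdot\theta|)\,d\sigma\lesssim1$. So the sum of \eqref{FT} over $j$ and $A$ is $O(1+l)$, while each term is $O(2^{-l})$. By Plancherel's theorem and \eqref{RM}, the short variation is bounded on $L^2$.

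For the long jumps let $\psi_k=\phi_{k-1}-\phi_k$, $u^s_j=K_j*\psi_{j-s}*g$, and let $a_s$ be the supremum of $|\widehat{K_0}|$ over $2^s\le|\xi|\le2^{s+2}$. By \eqref{FT}, $a_s\lesssim2^s$ for $s\le0$, and
\[
a_s\lesssim2^{-s/4}+\int_{|\Omega|>2^{s/4}}|\Omega|\,d\sigma\qquad(s>0).
\]
Hence $\sum a_s<\infty$. The Fourier supports give
\[
\sum_{j\ge k}u_j^s=\phi_{k-s}*\sum_ju^s_j+(\delta_0-\phi_{k-s})*(u^s_k+u^s_{k+1}).
\]
By Lemma \ref{smooth} and Plancherel's theorem, $W$ of this sequence has $L^{2,\infty}$ norm $O(a_s\|g\|_2)$. We sum over $s\in\Z$, using that $L^{2,\infty}$ is normable.

\subsection{Estimate for the bad part}
Outside a fixed dilate of each $Q$, only the terms $K_j*B_{j-s}$ with $s\ge5$ contribute. Let $\delta$ be as in Lemma \ref{Seeger} and put $l=\lfloor\delta s/(100d)\rfloor$. In the $s$-th term, discard the part of $\Omega$ where $|\Omega|>2^l$. The total $V_1$ of the discarded terms has $L^1$ norm
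\[
\lesssim\|f\|_1\sum_s\int_{|\Omega|>2^l}|\Omega|\,d\sigma\lesssim\|f\|_1.
\]

Fix $s$, assume $|\Omega|\le2^l$, and apply \eqref{cut} with $2^{2l}$ intervals at each scale. Since $2l\le s$, we have $|K_{A_{j,a}}|*|B_{j-s}|\lesssim2^{-l}$, and the $L^1$ norms of these functions sum to $O(\|f\|_1)$. So the last term in \eqref{cut} is $2^{-l/2}$-small.

Fix $a$. Mollifying the radial cutoff in $K_{A_{j,a}}$ at scale $2^{j-4l-2}$ gives a kernel $H_j$ with $\|K_{A_{j,a}}-H_j\|_1\lesssim2^{-4l}$. Lemma \ref{Seeger} applies to $H_j$ with $\mathcal M\lesssim2^{41dl}$. For each dyadic cube $P$ of side $2^j$ containing some $Q$ of side $2^{j-s}$, put
\[
u_P=K_{A_{j,a}}*(B_{j-s}\one_P),\qquad v_P=\Gamma_j^s*(B_{j-s}\one_P).
\]
Then $\sum|P|\le2^{sd}\|f\|_1$. By Lemma \ref{rank} with $A=2^{(d+1)s}$, the $a$-th term of \eqref{cut} is $(2^{-4l}+s2^{41dl-\delta s}+2^{-s})$-small. The sum over $a$ and $s$ converges. This proves (i).\qed

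\section{Proof of Theorem \ref{main} (ii)}

\begin{proposition}\label{planar}
Let $n=m^2$, where $m$ is a large power of $2$. If $\Omega$ is odd on $\Sp^1$, $\|\Omega\|_1\le1$ and $\|\Omega\|_\infty\le2^n$, then
\[
\|W(T_{\Omega,\epsilon}f)\|_{1,\infty}\lesssim\sqrt n\,(\log n)^4\|f\|_1.
\]
\end{proposition}

This implies (ii). The even part is covered by (i). Split the odd part into the pieces $\Omega_k$ on which its modulus lies in $(2^{k-1},2^k]$, or in $[0,1]$ for $k=0$. Put $a_k=\|\Omega_k\|_1+2^{-k}$, so that $\|\Omega_k/a_k\|_\infty\le4^k$. Apply the proposition to each $\Omega_k/a_k$, and then the inequality of Stein and N.~Weiss \cite{SW},
\[
\Big\|\sum_kF_k\Big\|_{1,\infty}\lesssim\sum_k\log(k+2)\,\|F_k\|_{1,\infty}.
\]
The resulting constant is $\sum_ka_k(k+2)^{1/2}\log^5(k+2)$, which is finite.

We turn to the proposition. Put $d\mu=|\Omega|\,d\sigma$. Let $\mathcal D_\nu$ be the dyadic partition of $\Sp^1$ into arcs $J$ of normalized length $|J|=2^{-\nu}$, with midpoints $\theta_J$. Let $R_{J,i}$ be the rectangle centred at $0$ with one side of length $2^i$ parallel to $\theta_J$ and the other of length $2^i|J|$.

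For a function $k$ on $\R$, write $k_\theta*g(x)=\int k(r)g(x-r\theta)\,dr$. Let $H^t_\theta$ be this operator for $k(r)=r^{-1}\one_{|r|>t}$. Since $\Omega$ is odd,
\[
2T_{\Omega,t}f=\int\Omega(\theta)H_\theta^tf\,d\sigma(\theta).
\]

\subsection{The stopping time}
We use the following \emph{weighted arcs} $(J,c_J)$, omitting those of weight zero:
\begin{enumerate}
\item[(a)] each $J\in\mathcal D_{km}$, $0\le k<4m$, with $c_J=\mu(J)$;
\item[(b)] the whole circle, with $c_J=1$;
\item[(c)] for each $k\ge0$, the maximal dyadic arcs with $\mu(3J)\ge2^k|J|$, with $c_J=2^k|J|/n$.
\end{enumerate}
Only $k\le n+5$ occur in (c), and for each $k$ the total length is $O(2^{-k})$ by the maximal theorem. Hence $\sum c_J\lesssim m$, $c_J\lesssim\min(1,2^n|J|)$, and each direction lies in $O(n)$ weighted arcs. By (b) and (c), every dyadic arc $J'$ lies in a weighted arc $J$ with
\begin{equation}\label{dom}
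\mu(3J')/|J'|\lesssim n\,c_J/|J|.
\end{equation}

Let $Q$ range over the maximal dyadic squares on which $f$ has average greater than $1$. Put $f_1=f\one_{\bigcup Q}$ and $f_0=f-f_1\le1$. For $y\in Q$ write $\ell(Q)=2^{\iota(y)}$. Let $\tau_J(y)$ be the largest integer $i\in(\iota(y),\iota(y)+n]$ with
\[
c_J\int_{y+2R_{J,i}}f>|R_{J,i}|,
\]
and let $\tau_J(y)=\iota(y)$ if there is none. We claim that if a convex set $S$ contains a translate of $cR_{J,i}$, then
\begin{equation}\label{dens}
\frac1{|S|}\int_Sf_1\one_{\tau_J\le i}\lesssim_c\frac1{c_J}.
\end{equation}
By covering, we may take $S$ to be a translate of $R_{J,i+1}$. If some $y\in S$ has $\tau_J(y)\le i<\iota(y)+n$, then the test failed at $(y,i+1)$, and \eqref{dens} follows. Otherwise only squares of side at most $2^{i-n}$ contribute. The integral is then $O(2^{2i}(|J|+2^{-n}))$, which suffices because $c_J\lesssim\min(1,2^n|J|)$.

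Define $\tau(y,\theta)=\max\{\tau_J(y):\theta\in3J\}$, the maximum being over weighted arcs. Let $E$ be the union of the squares $3Q$ and of the rectangles $y+CR_{J,\tau_J(y)}$ with $\tau_J(y)>\iota(y)$. Applying the maximal theorem to the dilates of each $R_{J,0}$ gives $|E|\lesssim m\|f\|_1$. For a suitable absolute $C$,
\begin{equation}\label{exc}
y+r\theta\in E\quad\text{whenever }y\in\textstyle\bigcup Q\text{ and }|r|\le2^{\tau(y,\theta)}.
\end{equation}
Finally put
\begin{gather*}
h^i_\theta=f_1\one_{\tau(\cdot,\theta)=i-m},\qquad G_{\theta,\nu}=\sum_i\phi_{i-\nu}*(\varphi_i)_\theta*h_\theta^i,\\
D_\theta=f_0+G_{\theta,4n},\qquad b^i_\theta=h^i_\theta-\phi_{i-4n}*(\varphi_i)_\theta*h^i_\theta.
\end{gather*}
Then $f=D_\theta+\sum_ib^i_\theta$ for every $\theta$.

\subsection{Estimate for the regular part}
Let $F_t=\int\Omega(\theta)H^t_\theta D_\theta\,d\sigma(\theta)$, with $F_0$ the $L^2$ limit as $t\to0$. Let $p=1+1/\log n$.

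\begin{lemma}\label{orth}
Let $F_I$, $I\in\mathcal D_\nu$, be Hilbert space valued functions with Fourier support in $\{|\xi\cdot\theta_I|\le C|I||\xi|\}$. Then $\|\sum_IF_I\|_p\lesssim p'(\sum_I\|F_I\|_p^p)^{1/p}$.
\end{lemma}

\begin{proof}
We may assume that $\nu$ is large. Let $P_I$ have symbol $\widehat\varphi\big(\xi\cdot\theta_I/(2C|I|\,\xi\cdot\theta_I^\perp)\big)$, so that $F_I=P_IF_I$. The supports of these symbols have bounded overlap. Thus $(F_I)\mapsto\sum P_IF_I$ is bounded from $L^2(\R^2\times\mathcal D_\nu)$ to $L^2$.

After a linear change of variables, each $P_I$ is the same Calder\'on--Zygmund operator. Decompose each $F_I$ in its own variables, at a common height. Estimate the good parts together in $L^2$ and the bad parts separately in $L^1$. This gives weak type $(1,1)$, and we interpolate.
\end{proof}

Write $D_\theta=\sum_{0\le k<4m}D_{\theta,k}$, where $D_{\theta,0}=f_0+G_{\theta,m}$ and $D_{\theta,k}=G_{\theta,(k+1)m}-G_{\theta,km}$ for $k\ge1$. Then $\widehat{D_{\theta,k}}$ is supported in $\{|\xi\cdot\theta|\le2^{1-km}|\xi|\}$. For $\theta\in I\in\mathcal D_{km}$ we claim
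\begin{equation}\label{Dnorm}
\|D_{\theta,k}\|_1\lesssim\|f\|_1,\qquad\|D_{\theta,k}\|_2^2\lesssim\frac{\|f\|_1}{\mu(I)},\qquad\|D_\theta\|_2^2\lesssim2^{4n}\|f\|_1.
\end{equation}
The first bound is clear. Expanding the square gives
\[
\|G_{\theta,\nu}\|_2^2\lesssim\sum_i\int h^i_\theta\,\Big(\Psi_i*\sum_{i'\le i}h_\theta^{i'}\Big),
\]
where $\Psi_i\ge0$ is a rapidly decreasing, $L^1$-normalized bump adapted to the $2^i\times2^{i-\nu}$ rectangle along $\theta$. For $\nu\le(k+1)m$ this rectangle contains $cR_{I,i-m}$. Also $\sum_{i'\le i}h^{i'}_\theta\le f_1\one_{\tau_I\le i-m}$. So \eqref{dens} gives the second bound. The third follows in the same way from the arc (b), since for $\nu=4n$ the bump $\Psi_i$ is at most $2^{4n}$ times an isotropic one.

For $l\in\Z$, let $\mathcal S^l$ be convolution on $\R$ with the $\ell^2$-valued kernel $(r^{-1}\one_{|r|\in A})_A$, where $A$ runs over the intervals $[2^{a2^{-l}},2^{(a+1)2^{-l}}]$, $a\in\Z$. Put $l_+=\max(l,0)$. For $l\ge0$ and $A\subset[2^j,2^{j+1}]$, the symbol of a component is
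\[
O\big(\min(2^{j-l}|\zeta|,\ 2^{-l},\ |2^j\zeta|^{-1})\big).
\]
For $l<0$ the components are sums of those with $l=0$. So the $L^2$ norm of $\mathcal S^l$ is $O((1+l_+)^{1/2}2^{-l_+/2})$. Its H\"ormander constant is $O(1+l_+)$, since a shell $|r|\sim2^j\gtrsim|y|$ contributes $O(\min(1,2^{l_+-j}|y|))$. By interpolation,
\[
\|\mathcal S^l\|_{p\to p}\lesssim p'(1+l_+)2^{-l_+/p'}.
\]

Let $\mathcal S$ be $\mathcal S^l$ or the Hilbert transform, and let $\mathcal S_\theta$ be its action in the direction $\theta$. By \eqref{Dnorm}, $\|D_{\theta,k}\|_p^p\lesssim\mu(I)^{1-p}\|f\|_1$. Lemma \ref{orth} and Minkowski's inequality on each arc give
\begin{equation}\label{Lp}
\begin{split}
\Big\|\int\Omega\,\mathcal S_\theta D_\theta\,d\sigma\Big\|_p&\lesssim p'\|\mathcal S\|_{p\to p}\sum_{k<4m}\Big(\sum_{I\in\mathcal D_{km}}\mu(I)\|f\|_1\Big)^{1/p}\\
&\lesssim mp'\|\mathcal S\|_{p\to p}\|f\|_1^{1/p}.
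\end{split}
\end{equation}

Apply \eqref{ls} with $t_k=2^{8nk}$, and \eqref{RM} in the variable $\log t$. Summing \eqref{Lp} over $l\ge-\log_2(8n)$ bounds the short variation in $L^p$ by $Cm(p')^4\|f\|_1^{1/p}$. For the long jumps, put $\Phi_k=\phi_{8n(k-1)}$ and write
\[
F_{t_k}=\Phi_k*F_0+\Phi_k*(F_{t_k}-F_{t_{k-2}})+\Phi_k*(F_{t_{k-2}}-F_0)+(\delta_0-\Phi_k)*F_{t_k}.
\]
For the first term use Lemma \ref{smooth} and \eqref{Lp}. For the others bound $W$ by twice the $\ell^2$ norm in $k$. The second term is handled by the Fefferman--Stein inequality, whose constant is $O(p')$, and by \eqref{Lp} with $l=-\log_2(8n)$. Both terms obey the same $L^p$ bound as the short variation.

The symbol of $H^t_\theta$ is $O(\min(1,|t\xi\cdot\theta|^{-1}))$, and that of $H^t_\theta-H^0_\theta$ is $O(t|\xi|)$. By the Cauchy--Schwarz inequality,
\[
|\widehat{F_t}-\widehat{F_0}|^2\lesssim t^2|\xi|^2\int|\widehat{D_\theta}|^2d\mu,\qquad|\widehat{F_t}|^2\lesssim\frac{2^n}{t|\xi|}\int|\widehat{D_\theta}|^2d\mu.
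\]
In the third term $t_{k-2}|\xi|\le2^{1-8n}$, and in the fourth $t_k|\xi|\ge2^{8n}$. By \eqref{Dnorm}, their $\ell^2$ norms are $1$-small. Since $(m(p')^4)^p\lesssim m(\log n)^4$, we conclude that
\[
|\{W(F_t)>1\}|\lesssim m(\log n)^4\|f\|_1.
\]

\subsection{Estimate for the remainder}
Consider $\sum_i\int\Omega\,H^t_\theta b^i_\theta\,d\sigma$. The radii $|r|\le2^{i+m}$ contribute to $V_1$ at most
\[
\sum_i\iint_0^{2^{i+m}}|b^i_\theta(x-r\theta)-b^i_\theta(x+r\theta)|\,\frac{dr}r\,d\mu(\theta).
\]
This has integral $O(m\|f\|_1)$ over $E^c$. Indeed, by \eqref{exc}, $h^i_\theta$ contributes only for $r>2^{i-m}$. For the smoothed part we use $\|\varphi_i(\cdot-r)-\varphi_i(\cdot+r)\|_1\lesssim\min(1,2^{-i}r)$.

For $s\ge m$, let $U^s_t$ be the sum over $i$ of the contributions of $2^{i+s}\le|r|<2^{i+s+1}$. We shall prove that
\begin{equation}\label{goal}
V_2(U^s_t)\text{ is }n^2s2^{-s/32}\text{-small}.
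\end{equation}
These numbers have bounded sum over $s\ge\sqrt n$, so this will complete the proof of the proposition.

Fix $s$ and put $\nu=2n+\lfloor s/2\rfloor$, $l=\lfloor s/16\rfloor$ and $g^j_\theta=h_\theta^{j-s}$. Cut each $[2^j,2^{j+1}]$ into $2^l$ equal intervals $A_{j,a}$. We have
\[
g^j_\theta\le\bar g^j:=f_1\one_{\iota\le j-s-m\le\iota+n},\qquad\sum_j\bar g^j\le(n+1)f_1.
\]
Moreover $\sum_{j'\le j}\bar g^{j'}$ has average $O(n)$ on every disc of radius at least $2^j$. For an interval $A$ and an arc $I$, define
\[
\omega_j(A,I)(x)=2^{-j}\int_I\int_{|r|\in A}g^j_\theta(x-r\theta)\,dr\,d\mu(\theta),
\]
and put $\omega_j(I)=\omega_j([2^{j-1},2^{j+2}],I)$.

\begin{lemma}\label{pos}
We have
\begin{align}
\sum_{I\in\mathcal D_\nu}\Big\|\sum_j\omega_j(I)\Big\|_2^2&\lesssim n^22^{-s/4}\|f\|_1,\label{small}\\
\sum_{j,a}\|\omega_j(3A_{j,a},\Sp^1)\|_2^2&\lesssim n^2s2^{-l}\|f\|_1.\label{thin}
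\end{align}
\end{lemma}

\begin{proof}
The left side of \eqref{small} is at most a constant times
\[
\sum_{j'\le j}2^{-j-2j'}\iiiint g^j_\theta(y)\,g^{j'}_{\theta'}(y-z)\,|\Omega(\theta')|\,dr\,dz\,dy\,d\mu(\theta).
\]
Here $\theta'$ is defined by $z+r\theta=r'\theta'$, and the region of integration has $|r|\sim2^j$, $|r'|\sim2^{j'}$ and $|\theta-\theta'|\lesssim2^{-\nu}$.

First let $|z|\ge2^{j-s/4}$. Necessarily $|z|\lesssim2^j$ and $|z\cdot\theta^\perp|\lesssim2^{j'-\nu}$. For fixed $z$, this confines $\theta$ to a set of measure $O(2^{j'-j-\nu+s/4})$, and then $r$ lies in a set of measure $O(2^{j'})$. So this region contributes
\[
\lesssim2^{2n-\nu+s/4}\sum_{j'\le j}2^{-2j}\iint_{|z|\lesssim2^j}\bar g^j(y)\bar g^{j'}(y-z)\,dz\,dy\lesssim n^22^{-s/4}\|f\|_1.
\]

Now let $|z|<2^{j-s/4}$. Then $j-j'=O(1)$. Fix $y,\theta,z$. On each of the two intervals of values of $r$, the direction $\theta'$ moves monotonically with speed comparable to $2^{-2j}|z\cdot\theta^\perp|$. It stays in $3J'$ for a dyadic arc $J'\ni\theta$ with $|J'|\sim2^{-j}|z\cdot\theta^\perp|$. Take $J\supset J'$ as in \eqref{dom}. Then
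\[
2^{-j}\int|\Omega(\theta')|\,dr\lesssim\frac{nc_J}{|J|},\qquad g^{j'}_{\theta'}\le f_1\one_{\tau_J\le j-s}.
\]
Also $z$ lies in a rectangle along $\theta$ with sides comparable to $2^{j-s/4}$ and $2^j|J|$, and this rectangle contains $cR_{J,j-s}$. By \eqref{dens}, the integral in $r$ and $z$, with the factor $2^{-j-2j'}$, is $O(n2^{-s/4})$ for each of the $O(n)$ weighted arcs $J\ni\theta$. Since $\sum_jg^j_\theta=f_1$, this proves \eqref{small}.

For \eqref{thin}, expand each square as an integral over pairs $\theta,\theta'$. The pairs with $\operatorname{dist}(\theta',\pm\theta)\le2^{-\nu}$ are controlled by \eqref{small}. For fixed $\theta$, cover the other $\theta'$ by $O(\nu)$ dyadic arcs $J'$ whose length is comparable to their distance from $\pm\theta$. For $\theta'\in J'$, the $r,r'$ integral is $O(2^{-2l})$ times a sum of four averages of $g^j_{\theta'}$ over parallelograms. Each parallelogram contains a translate of $cR_{J',j-s}$.

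With $J$ as in \eqref{dom}, we have $R_{J',j-s}\subset CR_{J,j-s}$. So by \eqref{dens} these averages are $O(|J|/(|J'|c_J))$, and their integral over $J'$ with respect to $\mu$ is $O(n)$. Summing over $J'$, $a$ and $j$ gives $O(n\nu2^{-l}\|f\|_1)$.
\end{proof}

Apply \eqref{cut} to $U^s$. The mass of $|\varphi_{j-s}|$ outside $|r|\le2^{j-l}$ is $O(2^{l-s})$. Hence, with $\omega=\omega_j(3A_{j,a},\Sp^1)$,
\[
\int_{A_{j,a}}|u|\lesssim\omega+|\phi_{j-s-4n}|*\omega+e_{j,a},\qquad\sum_{j,a}\|e_{j,a}\|_1\lesssim2^{l-s}\|f\|_1.
\]
By \eqref{thin}, the last term of \eqref{cut} satisfies \eqref{goal}.

Fix $a$, and put $k^j=r^{-1}\one_{|r|\in A_{j,a}}$ and $\tilde k^j=k^j*\varphi_{j-\nu}$. Let $\mathcal P$ consist of the dyadic squares $P$ of side $2^j$, $j\in\Z$, on which $\bar g^j$ is not identically zero. Then $\sum|P|\lesssim2^{2(s+m+n)}\|f\|_1$. Define
\begin{align*}
u_P&=\int\Omega(\theta)\,\big(k^j_\theta-\phi_{j-s-4n}*(\varphi_{j-s}*k^j)_\theta\big)*(g^j_\theta\one_P)\,d\sigma(\theta),\\
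v_P&=(\delta_0-\phi_{j-s-4n})*\int\Omega(\theta)\,\tilde k^j_\theta*(g^j_\theta\one_P)\,d\sigma(\theta).
\end{align*}
The $a$-th term of \eqref{cut} is the variation of $\sum_{\ell(P)\ge2^k}u_P$. Since $k^j$ has total variation $O(2^{-j})$, and $\phi,\varphi$ decay rapidly,
\[
\sum_P\big(\|u_P-v_P\|_1+\|u_P\one_{(9P)^c}\|_1\big)\lesssim2^{-s/2}\|f\|_1.
\]

It remains to bound $\sum\varepsilon_Pv_P$ in $L^2$. The contribution of a direction $\theta$ at scale $j$ has frequencies with $|\xi\cdot\theta|\le2^{\nu+1-j}$ and $|\xi|\ge2^{s+4n-j}$. Therefore $|\xi\cdot\theta|\le2^{1-\nu}|\xi|$, and the contributions of the arcs $I\in\mathcal D_\nu$ are almost orthogonal. By duality with the maximal theorem, $\|\sum_j|\phi_{j-s-4n}|*Y_j\|_2\lesssim\|\sum_jY_j\|_2$ for $Y_j\ge0$. Hence
\[
\Big\|\sum_P\varepsilon_Pv_P\Big\|_2^2\lesssim\sum_{I\in\mathcal D_\nu}\Big\|\sum_j\int_I|\tilde k^j|_\theta*g^j_\theta\,d\mu(\theta)\Big\|_2^2.
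\]
Because $\tilde k^j$ is odd, it vanishes at $0$, and
\[
|\tilde k^j(r)|\lesssim2^{-j}\one_{2^{j-1}\le|r|\le2^{j+2}}+2^{-2\nu}2^{-2j}|r|(1+2^{-j}|r|)^{-4}.
\]
The first term is covered by \eqref{small}. In polar coordinates, the second contributes at most
\[
C2^{2n-4\nu}\Big\|\sum_j\big(2^{-2j}(1+2^{-j}|\cdot|)^{-4}\big)*\bar g^j\Big\|_2^2\lesssim2^{2n-4\nu}n^2\|f\|_1,
\]
as one sees by expanding the square.

So Lemma \ref{rank} applies with $B\lesssim n2^{-s/8}\|f\|_1^{1/2}$ and $A=2^{3s+2m+2n}$. The $a$-th term of \eqref{cut} is therefore $n^2s2^{-s/8}$-small. Summing over the $2^l$ values of $a$ proves \eqref{goal}.\qed

\section{Proof of Theorem \ref{counter}}

\begin{proposition}\label{quant}
For each large $n$ there is an odd function $\Omega_n$ on $\Sp^{d-1}$ with $\|\Omega_n\|_{H^1}\lesssim1$ and $\log\log(e^e+\|\Omega_n\|_\infty)\lesssim n\log n$, such that
\[
\|T_{\Omega_n}\|_{L^1\to L^{1,\infty}}\gtrsim\sqrt n,\qquad\|M_{\Omega_n}\|_{L^1\to L^{1,\infty}}\gtrsim n.
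\]
\end{proposition}

This implies the theorem. Let $X$ be the Banach space of odd functions in $H^1\cap L(\log\log L)^a$. Then $\|\Omega_n\|_X\lesssim(n\log n)^a=o(\sqrt n)$. For odd $\Omega$, both operators have $L^2$ norm $O(\|\Omega\|_1)$. So the set of $\Omega\in X$ for which $T_\Omega$ has weak type constant at most $C$ is closed. It has empty interior, since otherwise the weak type constant would be $O(\|\Omega\|_X)$ on all of $X$. The same holds for $M_\Omega$, and Baire's theorem gives the required $\Omega$.

\subsection{A model on a torus}
A \emph{system} consists of finite sets $\mathcal C$ (coordinates) and $\Theta$, an even integer $D\ge2$, and the following numbers:
\begin{itemize}
\item distinct even integers $a_c$ and distinct odd integers $b_c$, for $c\in\mathcal C$;
\item even integers $x_\theta\in[0,D]$, for $\theta\in\Theta$, one of which is $0$.
\end{itemize}
We require $|a_c|\le D$ and $|b_c-x_\theta|\le D$. The \emph{speed} of $c$ for $\theta$ is
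\[
e_\theta(c)=\max(a_c,\ b_c-x_\theta).
\]
For fixed $\theta$ the speeds are distinct. We call $c$ \emph{active} for $\theta$ if $b_c-x_\theta>a_c$.

We work on $\T^{\mathcal C}$, where $\T=\R/\Z$, with probability $\mathbb P$ and expectation $\mathbb E$. Define a multiplier operator $\mathcal H_\theta$ as follows. For a frequency $\kappa\ne0$, let $c$ be the fastest coordinate with $\kappa_c\ne0$. The symbol is $-i\sgn\kappa_c$ if $c$ is active, and $0$ otherwise. It is also $0$ at $\kappa=0$. If all variables of $G$ are faster than all variables of $F$, then
\begin{equation}\label{prod}
\mathcal H_\theta(FG)=F\,\mathcal H_\theta G+(\mathbb EG)\,\mathcal H_\theta F.
\end{equation}
Let $\mathcal E_{\theta,t}$ integrate out the coordinates of speed greater than $t$. Let $\mathcal T$ and $\mathcal A_t$ be the averages over $\theta\in\Theta$ of $\mathcal H_\theta$ and $\mathcal E_{\theta,t}$.

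Put $p=n^{-2}$, $M=n^3$ and $\chi=\one_{[0,p]}$. We construct systems of levels $k=0,\dots,n$, each with a function $F_k\ge0$ of mean $1$. At level $0$ take $\mathcal C=\emptyset$, one index $\theta$, $D=2$ and $F_0=1$.

Given level $k$, the new index set is $\Theta\times\{1,2\}$, with $x_{(\theta,1)}=x_\theta$ and $x_{(\theta,2)}=x_\theta+12D$. The new coordinates form $M$ \emph{stages} $j=0,\dots,M-1$. Each stage consists of $z_1,z_2\in\T$ and $y_1,y_2\in\T^{\mathcal C}$. For stage $0$ the exponents and the resulting speeds are:
\[
\begin{array}{c|c|c|c}
&(a,b)&\text{speed for }(\theta,1)&\text{speed for }(\theta,2)\\\hline
z_1&(-4D,\ 1-2D)&\text{in }(-3D,-D),\text{ active}&-4D,\text{ inactive}\\
y_{1,c}&(a_c,\ b_c)&e_\theta(c)&\text{in }[-D,D]\\
z_2&(-8D,\ 3D+1)&\text{in }(2D,4D),\text{ active}&-8D,\text{ inactive}\\
y_{2,c}&(a_c-6D,\ b_c+6D)&\text{in }[5D,7D]&e_\theta(c)-6D
\end{array}
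\]
For stage $j$, add $16Dj$ to every $a$ and $b$. This is a system, with $16DM$ in place of $D$.

Later stages are faster for all indices. Within a stage, the order from slow to fast is $z_1,y_1,z_2,y_2$ for $(\theta,1)$, and $z_2,y_2,z_1,y_1$ for $(\theta,2)$. On $y_i$, the index $(\theta,i)$ has the same order and the same active coordinates as $\theta$.

Using the variables of stage $j$, write $\chi_i=\chi(z_i)$ and put
\[
X_j=\frac{2-p}{p}\,\chi_1F_k(y_1)\,\chi_2F_k(y_2),\qquad Y_j=(1-\chi_1)(1-\chi_2).
\]
Define $F^{(M)}=1$, $F^{(j)}=X_j+Y_jF^{(j+1)}$ and $F_{k+1}=F^{(0)}$. Since $\mathbb EX_j+\mathbb EY_j=1$, every $F^{(j)}$ has mean $1$.

Say that a point \emph{exits through $i$ at stage $j$} if $\chi_1=\chi_2=0$ at all earlier stages, while $\chi_i=1$ and $\chi_{3-i}=0$ at stage $j$. The probability of not exiting is at most $p^2/(2p-p^2)+(1-p)^{2M}\le2p$. Since $F_{k+1}$ vanishes at points that exit,
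\begin{equation}\label{supp}
\mathbb P(F_k\ne0)\le2p\qquad(k\ge1).
\end{equation}
Also $\|F_{k+1}\|_\infty\le2p^{-1}\|F_k\|_\infty^2$. Hence, at level $n$,
\begin{equation}\label{size}
\log D+\log\#\mathcal C\lesssim n\log n,\qquad\log\|F_n\|_\infty\lesssim2^n\log n.
\end{equation}

\subsection{Estimate for the singular integral}
Let
\[
\tilde\chi(z)=\frac1\pi\log\Big|\frac{\sin\pi z}{\sin\pi(z-p)}\Big|
\]
be the conjugate function of $\chi$, and write $\tilde\chi_i=\tilde\chi(z_i)$. Let $k\ge1$. Outside the set where $\chi_iF_k(y_i)\ne0$ for some $i$, the rule \eqref{prod} gives
\begin{align*}
\mathcal H_{(\theta,1)}X_j&=(2-p)\big(\tilde\chi_1+\chi_1\mathcal H_\theta F_k(y_1)\big),\\
\mathcal H_{(\theta,2)}X_j&=(2-p)\,\chi_2\mathcal H_\theta F_k(y_2),\\
\mathcal H_{(\theta,1)}Y_j&=-(1-p)\tilde\chi_1-(1-\chi_1)\tilde\chi_2,\qquad\mathcal H_{(\theta,2)}Y_j=0.
\end{align*}
By \eqref{supp} the excluded set has probability at most $4p^2$. Outside it,
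\[
\mathcal TF^{(j)}=\tfrac12\big(\tilde\chi_1-(1-\chi_1)\tilde\chi_2\big)+\big(1-\tfrac p2\big)\sum_{i=1}^2\chi_i\,\mathcal TF_k(y_i)+Y_j\,\mathcal TF^{(j+1)}.
\]

Conditionally on $\chi_i=1$ and $\chi_{3-i}=0$, the right side is a sum of independent terms. Two of them are $\pm\frac12\tilde\chi_i$ and $(1-\frac p2)\mathcal TF_k(y_i)$. On $[0,p]$ the function $\tilde\chi$ is odd about $p/2$, and on $[2p/3,3p/4]$ it lies between an absolute constant $c>0$ and $1$. So the conditional characteristic function of $\pm\frac12\tilde\chi_i$ has modulus at most $1-c_0s^2$ for $|s|\le1$, with $c_0>0$ absolute.

Conditionally on $Y_j=1$, the right side is $\mathcal TF^{(j+1)}$ plus an independent term. Write $\beta_k(s)=|\mathbb Ee^{is\mathcal TF_k}|$ and $\beta^{(j)}(s)=|\mathbb Ee^{is\mathcal TF^{(j)}}|$. We obtain
\[
\beta^{(j)}(s)\le(1-p)^2\beta^{(j+1)}(s)+2p(1-p)(1-c_0s^2)\,\beta_k\big((1-\tfrac p2)s\big)+O(p^2).
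\]
Iterating over the stages gives
\[
\beta_{k+1}(s)\le(1-c_0s^2)\,\beta_k\big((1-\tfrac p2)s\big)+O(p).
\]
Iterating over the levels gives $\beta_n(s)\le e^{-c_1ns^2}+O(1/n)$. Take $s=C/\sqrt n$ so that $\beta_n(s)\le\frac12$. Since $1-\beta_n(s)\le\frac14+2\,\mathbb P(|s\mathcal TF_n|>\frac14)$, it follows that
\begin{equation}\label{lowT}
\mathbb P\big(|\mathcal TF_n|\ge c\sqrt n\big)\ge\tfrac18.
\end{equation}

\subsection{Estimate for the maximal function}
Let $\mathcal M_k=\max_{|t|\le D}\mathcal A_tF_k$, with $t$ an integer and $D$ the parameter of level $k$. Suppose that a point exits through $i$ at stage $j$. For $|t|\le D$, put $t'=t+16Dj$ if $i=1$, and $t'=t+16Dj-6D$ if $i=2$. For every new index, the earlier stages have speed at most $t'$ and the later stages have speed greater than $t'$. The table shows that at this point
\[
\mathcal E_{(\theta,i),t'}F_{k+1}\ge\mathcal E_{(\theta,i),t'}X_j=(2-p)\,\mathcal E_{\theta,t}F_k(y_i).
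\]
If $i=2$, then $\mathcal E_{(\theta,1),t'}$ integrates out all stages from $j$ on, so that $\mathcal E_{(\theta,1),t'}F_{k+1}=1$. Therefore
\[
\mathcal M_{k+1}\ge(1-\tfrac p2)\mathcal M_k(y_i)+\tfrac12\one_{i=2}.
\]
Given that the point exits, $i$ is a fair coin and $y_i$ is uniform and independent of it. With probability at least $(1-2pn)/2$, a point exits at all $n$ levels, and does so through $2$ at least $n/2$ times. Hence
\begin{equation}\label{lowM}
\mathbb P(\mathcal M_n\ge n/5)\ge\tfrac13.
\end{equation}

\subsection{Transference to $\R^d$}
Work at level $n$, and let $R=(nD\,\#\mathcal C\,\|F_n\|_\infty)^{32}$. For $0<\rho\le1$, let $\Omega^\rho\,d\sigma$ be the image of the measure
\[
\rho^{-1}\sgn(v)\,\one_{\rho/2\le|v|\le\rho}\,dv\,dw\qquad\text{on }\R\times[0,1]^{d-2}
\]
under $(v,w)\mapsto(1,v,w)/|(1,v,w)|$. Then $\|\Omega^\rho\|_1=1$ and $\|\Omega^\rho\|_\infty\lesssim1/\rho$. Cutting $[0,1]^{d-2}$ into cubes of side about $\rho$ gives an atomic decomposition, so $\|\Omega^\rho\|_{H^1}\lesssim1$. Put $\rho_\theta=R^{-x_\theta}$ and
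\[
\Omega_n(u)=2^{-n}\sum_{\theta\in\Theta}\big(\Omega^{\rho_\theta}(u)-\Omega^{\rho_\theta}(-u)\big).
\]
There is no cancellation in this sum. We have $\|\Omega_n\|_{H^1}\lesssim1$ and $\|\Omega_n\|_\infty\lesssim R^D$, so \eqref{size} gives the size bound in Proposition \ref{quant}.

Let $P\ge0$ be the Fej\'er mean of $F_n$ of degree $\lfloor R^{1/4}\rfloor$ in each variable. The function $F_n$ depends on each variable only through $\chi$. Hence
\[
\|P-F_n\|_2^2\lesssim\|F_n\|_\infty^2\,\#\mathcal C\,R^{-1/8},\qquad\text{so}\qquad\|P-F_n\|_2\lesssim(nD)^{-2}.
\]
The operators $\mathcal T$ and $\mathcal A_t$ are $L^2$ contractions. So \eqref{lowT} and \eqref{lowM} hold for $P$, with smaller constants.

For $z\in\T^{\mathcal C}$ and $x\in\R^d$, put $P_z(x)=P\big((z_c+R^{a_c}x_1+R^{b_c}x_2)_c\big)$. A frequency $\kappa\neq0$ of $P$ becomes a frequency $\xi$ of $P_z$ with
\[
\xi\cdot(1,v,w)=\sum_c\kappa_c\,(R^{a_c}+vR^{b_c}).
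\]
For $\rho_\theta/2\le|v|\le\rho_\theta$, the $c$-th bracket has size comparable to $R^{e_\theta(c)}$. Since $|\kappa_c|\le R^{1/4}$, the fastest $c$ with $\kappa_c\ne0$ dominates the sum. The sum therefore has sign $\sgn(\kappa_cv)$ if $c$ is active, and $\sgn\kappa_c$ otherwise. Its modulus lies between constant multiples of $R^{e_\theta(c)}$ and $R^{e_\theta(c)+1/4}$.

The symbol of $T_{\Omega_n}$ is $-\frac{i\pi}2\int\Omega_n(u)\sgn(\xi\cdot u)\,d\sigma(u)$. Near each such $\xi$, it is thus constant and equal to $\pi$ times the symbol of $\mathcal T$ at $\kappa$. Let $\psi$ be a Schwartz function with $\widehat\psi$ compactly supported and $\psi\ge1$ on the unit ball. For small $\epsilon$,
\[
T_{\Omega_n}\big((P_z-1)\psi(\epsilon\,\cdot)\big)=\pi\,(\mathcal TP)_z\,\psi(\epsilon\,\cdot).
\]
Integrate the weak type inequality over $z$. Since $\|P-1\|_1\le2$, \eqref{lowT} gives $\|T_{\Omega_n}\|_{L^1\to L^{1,\infty}}\gtrsim\sqrt n$.

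For $f\ge0$ and $r>0$ we have
\[
M_{\Omega_n}f(x)\ge2^{-n}\sum_\theta\int|\Omega^{\rho_\theta}(u)|\int_0^1f(x-rsu)s^{d-1}\,ds\,d\sigma(u).
\]
Take $r=R^{-t-1/2}$. At the frequency $\xi$, the inner integral has symbol $1/d+O(R^{-1/4})$ if $e_\theta(c)\le t$, and $O(R^{-1/2})$ otherwise. So for $f=P_z$ the right side is $(d^{-1}\mathcal A_tP+e_t)_z$, with $\|e_t\|_2\lesssim R^{-1/4}\|F_n\|_\infty$. The sum of these errors over $|t|\le D$ has $L^2$ norm $o(1)$. Test the weak type inequality on $P_z$ restricted to a large ball, and integrate over $z$. Then \eqref{lowM} gives $\|M_{\Omega_n}\|_{L^1\to L^{1,\infty}}\gtrsim n$.\qed

\appendix
\section{Auxiliary estimates}

\subsection*{Estimates of Seeger}
We used \cite[Lemmas 2.1 and 2.2]{Se} in the following form.

\begin{lemma}\label{Seeger}
There is $\delta=\delta(d)\in(0,1)$ with the following property. Let $H_j$ be supported in $\{2^{j-2}\le|y|\le2^{j+2}\}$, with $|\partial_r^kH_j(r\theta)|\le\mathcal Mr^{-d-k}$ for $0\le k\le10d$. For each $s\ge5$ there are kernels $\Gamma^s_j$ such that
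\begin{gather*}
\Big\|\sum_j\Gamma^s_j*\sum_{\ell(Q)=2^{j-s}}b_Q\Big\|_2^2\lesssim\mathcal M^22^{-2\delta s}\sum_Q\|b_Q\|_1,\\
\|(H_j-\Gamma_j^s)*b_Q\|_1\lesssim\mathcal M2^{-\delta s}\|b_Q\|_1\qquad\text{if }\ell(Q)=2^{j-s},
\end{gather*}
whenever the $b_Q$ are supported in disjoint dyadic cubes $Q$, have mean zero, and satisfy $\|b_Q\|_1\lesssim|Q|$.
\end{lemma}

\subsection*{Proof of Lemma \ref{smooth}}
Let $\mathbb E_k$ be the dyadic conditional expectation at scale $2^k$. The square function $(\sum_k|\phi_k*F-\mathbb E_kF|^2)^{1/2}$ is bounded on $L^2$ \cite[Section 3]{JSW}. So for weak type $(2,2)$ it suffices to treat a finite real dyadic martingale $(F_k)$ generated by $F$. Let $d_k$ be its differences, $S$ its square function and $F^*$ its maximal function.

Fix $\lambda$. Stop each time the martingale has moved by more than $\lambda$ since the previous stop. Every jump larger than $2\lambda$ contains a stop. Let $H_k$ be $F_{k-1}$ minus the value at the last stop before time $k$. Then $H_k$ is predictable and $|H_k|\le\lambda$. Expanding the squares of the increments between stops gives
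\[
\lambda^2N_{2\lambda}\le S^2+2|Z_\lambda|,\qquad Z_\lambda=\sum_kH_kd_k,\qquad\|Z_\lambda\|_2\le\lambda\|F\|_2.
\]
Outside the union of $\{F^*>\alpha\}$, $\{S>\alpha\}$ and the sets $\{|Z_{2^{-i}\alpha}|>\alpha^2\}$, $i\ge0$, we therefore have $\sup_\lambda\lambda^2N_\lambda\lesssim\alpha^2$. This union has measure $O(\alpha^{-2}\|F\|_2^2)$.

Weak type $(1,1)$ follows by the Calder\'on--Zygmund decomposition, because
\[
\sum_k\int_{(2Q)^c}|\phi_k*b_Q|\lesssim\|b_Q\|_1
\]
when $b_Q$ has mean zero. The $L^p$ bound follows by Marcinkiewicz interpolation.\qed

\end{document}
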